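\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bsH}{\boldsymbol H}
\newcommand{\bsB}{\boldsymbol B}
\newcommand{\DA}{\boldsymbol D_{\boldsymbol A}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
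\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Witten Index and Hyperinvariant Subspaces]{The Witten Index, Generalized Zero Modes, and Hyperinvariant Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonzero Fredholm index forces an operator $T$ to have a kernel or a cokernel, and hence a subspace that is invariant under everything commuting with $T$. We prove that the last conclusion remains true for the Witten index $W_r(T)$, although $T$ and $T^*$ need not have eigenvectors.

Let $T$ be closed and densely defined, with $\dom(T)=\dom(T^*)$, and suppose that $C=T^*T-TT^*$ is bounded and that $|C|^{1/2}(T^*T+I)^{-1}$ is Hilbert--Schmidt. This covers all bounded operators with trace class self-commutator, as well as the non-Fredholm model operators $(d/dt)+\boldsymbol A$ of Carey, Gesztesy, Levitina, and Sukochev. If $W_r(T)\neq0$, or merely if the spectral shift function $\xi(\,\cdot\,;TT^*,T^*T)$ is nonzero, then $T$ has a nontrivial hyperinvariant subspace. In particular, every nonscalar hyponormal operator with trace class self-commutator has one.

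The proof identifies what the Witten index counts. For a.e.\ $z\in\bbC$,
\[
W_r(T-z)=\int_0^1 \big[\dim\cN_c(T-z)-\dim\cN_c((T-z)^*)\big]\,dc,
\]
where $\cN_c$ is a finite-dimensional space of generalized zero modes of order $c$.
\end{abstract}

\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}\label{s1}

A nonzero Fredholm index says a good deal about an operator $T$. One of the equations $Tf=0$, $T^*f=0$ has solutions, the index counts them, and the symmetries of $T$ preserve $\ker(T)$ and $\ran(T)$. The purpose of this paper is to determine what is left of these facts when the Fredholm property is lost.

Let $T$ be a closed, densely defined operator in a separable complex Hilbert space $\cH$, and suppose that the resolvents of $T^*T$ and $TT^*$ differ by a trace class operator. Following \cite{BGGSS87} and \cite{GS88}, one sets
\begin{equation}\label{1.1}
\Delta_r(T,\lambda)=(-\lambda)\tr\big((T^*T-\lambda)^{-1}-(TT^*-\lambda)^{-1}\big),\quad\lambda<0,
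\end{equation}
and defines the Witten index by $W_r(T)=\lim_{\lambda\uparrow0}\Delta_r(T,\lambda)$ if the limit exists. In terms of the spectral shift function, normalized to vanish on $(-\infty,0)$,
\begin{equation}\label{1.2}
\Delta_r(T,\lambda)=(-\lambda)\int_0^\infty\frac{\xi(\nu;TT^*,T^*T)\,d\nu}{(\nu-\lambda)^2}.
\end{equation}

Much is known about how to evaluate this index. For the model operator $\DA=(d/dt)+\boldsymbol A$, built from a path of self-adjoint operators with asymptotes $A_\pm$, it is the mean of the one-sided Lebesgue values of $\xi(\,\cdot\,;A_+,A_-)$ at zero. This line of work began with \cite{Pu08}, \cite{GLMST11}, and \cite{CGPST17}. It reached relatively Hilbert--Schmidt perturbations in \cite{CGLS16}, which is our point of departure, and higher dimensions in \cite{CLPS22}, \cite{CGLNSZ23}, and \cite{FK26}. The value can be any real number, and \cite{CGLS16} leaves its significance open. The formulas just mentioned equate one trace with another. They do not say what a nonzero value implies about the operator itself.

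We address this question under Hypothesis \ref{h3.1}, an abstract form of the relatively Hilbert--Schmidt condition of \cite{CGLS16}. For bounded $T$ it says precisely that $T^*T-TT^*$ is trace class, that is, that \eqref{1.1} is defined. A closed subspace is called \emph{hyperinvariant} if it is invariant under all bounded $S$ with $ST\subseteq TS$, and \emph{nontrivial} if it differs from $\{0\}$ and $\cH$.

{\it Our principal result, Theorem \ref{t5.4}, states that $T$ has a nontrivial hyperinvariant subspace whenever $\xi(\,\cdot\,;TT^*,T^*T)$ is not zero a.e., and in particular whenever $W_r(T)\ne0$.}

It rests on a description of what the Witten index counts. A generalized zero mode of $T$ of order $c>0$ is a coordinatewise limit, as $s\downarrow0$, of vectors $e_s$ with $\|Te_s\|^2+s\|e_s\|^2=O(s^c)$. For $c<1$ it need not belong to $\cH$. Writing $\cN_c(T)$ for the space of these limits, we prove in Theorem \ref{t4.6} that
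\begin{equation}\label{1.3}
W_r(T-z)=\int_0^1\big[\dim\cN_c(T-z)-\dim\cN_c((T-z)^*)\big]\,dc\quad\text{for a.e.\ }z\in\bbC .
\end{equation}

To place the principal result, we recall what is known for bounded operators. In that case $-W_r(T-z)$ is the Pincus principal function of $T$ (see \cite{HH73}, \cite{CP77}, \cite{CP86}, and Remark \ref{r6.2}). Its bearing on invariant subspaces has been studied mainly for hyponormal operators, for which $T^*T\ge TT^*$. Berger \cite{Be78} used it to find invariant subspaces for their high powers. Brown found invariant subspaces for subnormal operators \cite{Br78} and for hyponormal operators with thick spectrum \cite{Br87}. The recent preprint \cite{Pa26} proves that all hyponormal, and even all paranormal, operators have invariant subspaces; see also \cite{GJWZ26} for trace class perturbations of subnormal operators. We claim no novelty for the existence of invariant subspaces in the hyponormal case.

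Hyperinvariant subspaces are a different matter, and some nonscalar Hilbert space operators have none \cite{OA26}. They are known to exist for nonscalar cyclic subnormal operators \cite{Th86}, and for nonscalar hyponormal operators that are trace class perturbations of tridiagonal ones \cite{CG}. Corollary \ref{c6.1} settles the problem for all hyponormal operators with trace class self-commutator, and hence for all finitely multicyclic ones. It also covers every operator whose self-commutator is trace class with nonzero trace. To our knowledge the conclusion is new even for self-commutators of rank one.

Two limitations should be stated. Formula \eqref{1.3} is asserted for almost every $z$, not at a prescribed point. Moreover, we do not settle the hyperinvariant subspace problem for operators with trace class self-commutator and vanishing principal function.

\section{An Outline of the Method}\label{s2}

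The argument has four steps.

$\mathbf{I}$. We write the regularization parameter as $-\lambda=s=|w|^2$, $w\in\bbC$, and regard the resolvents of $(T-z)^*(T-z)$ and $(T-z)(T-z)^*$ as functions of $(z,w)\in\bbR^4$. Certain renormalized logarithms of modified Fredholm determinants then turn out to be superharmonic. The computation is elementary, but it was suggested by the ADHM construction of instantons \cite{ADHM78}, \cite{Do84}.

$\mathbf{II}$. Potential theory shows that, for a.e.\ $z$, the eigenvalues of an associated Birman--Schwinger operator grow like powers $s^{-\beta_j(z)}$. The Witten index is the difference of the sums of the exponents belonging to $T^*$ and to $T$. These exponents play the role that the mosaic plays in \cite{CP77}.

$\mathbf{III}$. At a gap between exponents the corresponding spectral projections converge as $s\downarrow 0$, as in Ruelle's proof of the multiplicative ergodic theorem \cite{Ru82}. This produces the zero modes. As $z$ ranges over a set $F$ of positive measure, they define a compact operator $J:\cH\to L^2(F)$, and the commutant of $T$ acts on the values of $J$ through matrices of finite size.

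$\mathbf{IV}$. {\bf The main result.} Any algebra that acts in this manner has an invariant subspace. We construct two vectors witnessing this by an iteration in the spirit of Brown \cite{Br78}. Each step is carried out by random sampling, as in Maurey's empirical method \cite{Pi81}.

\smallskip

{\bf Notation.} The scalar product $(\cdot\,,\cdot)$ is linear in its second argument. The bounded, Hilbert--Schmidt, and trace class operators are denoted by $\cB(\cH)$, $\cB_2$, and $\cB_1$, the Hilbert--Schmidt norm by $\|\cdot\|_2$, and the modified Fredholm determinant by ${\det}_2$ (see \cite[Ch.~9]{Si05}). We fix an orthonormal basis $\{\psi_i\}_{i\in\bbN}$ of $\cH$, let $P_n$ be the projection onto the span of its first $n$ vectors, and put $Q_n=I-P_n$. Lebesgue measure in $\bbC$ is written $d^2z$, and $|\Omega|$ and $\chi_\Omega$ are the measure and the characteristic function of a set $\Omega$. All sets are measurable.

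\section{The Setting and the Superharmonic Determinants}\label{s3}

\begin{hypothesis}\label{h3.1}
Let $T$ be a closed, densely defined operator in a separable, infinite-dimensional, complex Hilbert space $\cH$. Assume: \\
$(i)$ $\dom(T)=\dom(T^*)$. \\
$(ii)$ There is $C=C^*\in\cB(\cH)$ with $\|Tf\|^2-\|T^*f\|^2=(f,Cf)$, $f\in\dom(T)$. \\
$(iii)$ $|C|^{1/2}(T^*T+I)^{-1}\in\cB_2$.
\end{hypothesis}

This hypothesis is in force throughout Sections \ref{s3} and \ref{s4}. Let $z\in\bbC$, $s>0$, and $T_z=T-z$, and let $C_\pm\ge0$ be the positive and negative parts of $C$. Conditions $(i)$ and $(ii)$ give $T_z^*T_z=T_zT_z^*+C$. We may therefore define
\begin{equation}\label{3.1}
\begin{gathered}
R_+=(T_zT_z^*+s)^{-1},\qquad R_-=(T_z^*T_z+s)^{-1},\\
G=(T_zT_z^*+C_++s)^{-1}=(T_z^*T_z+C_-+s)^{-1},\qquad Y_\pm=R_\pm-G\ge0 .
\end{gathered}
\end{equation}
The arguments $(z,s)$ are usually suppressed. The operator $T^*$ also satisfies Hypothesis \ref{h3.1}. Replacing $(T,z)$ by $(T^*,\bar z)$ preserves $G$ and interchanges the subscripts $\pm$. It thus suffices to treat the sign $+$, and we write $D=C_+^{1/2}$.

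Let $\cD$ be $\dom(T)$ with the graph norm, so that $\cD\subseteq\cH\subseteq\cD'$. The operators $T$ and $T^*$ map $\cD\to\cH$ and $\cH\to\cD'$ boundedly, and $G$, $R_\pm$ are smooth functions of $(z,s)$ with values in the bounded operators $\cD'\to\cD$. Products such as $GT_z$ and $T_zGT_z^*$ are understood in this sense, and are bounded in $\cH$.

Put $G_0=G(0,1)$ and $\delta=G_0^{-1}-G^{-1}=zT^*+\bar zT+1-|z|^2-s$. Then
\begin{equation}\label{3.2}
G=(I+G\delta)G_0=G_0+G_0\delta G_0+G_0\delta G\delta G_0 .
\end{equation}
Since $G_0=(I-G_0C_-)(T^*T+I)^{-1}$, condition $(iii)$ gives $G_0D\in\cB_2$. By \eqref{3.2}, $GD$ is a smooth $\cB_2$-valued function. We introduce the Birman--Schwinger operators
\begin{equation}
M=I+DR_+D,\qquad N=I-DGD .
\end{equation}
The resolvent identity $R_+-G=R_+D^2G=GD^2R_+$ yields
\begin{equation}\label{3.4}
N=M^{-1},\qquad R_+D=GDM,\qquad Y_+=GDMDG\in\cB_1 .
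\end{equation}
In particular, $0\le N\le I$, $N$ increases with $s$, and $I\le M\le1+\|C\|/s$. Moreover,
\begin{equation}\label{3.5}
\Delta_r(T_z,-s)=s\tr(Y_--Y_+).
\end{equation}

From now on, functions of $(z,s)$ are also viewed as functions of $(z,w)\in\bbC^2$, $w\neq0$, by setting $s=|w|^2$. The operator $\cL=\partial_z\partial_{\bar z}+\partial_w\partial_{\bar w}$ is one quarter of the Laplacian in $\bbR^4$.

\begin{lemma}\label{l3.2}
Let $\Xi_+=sY_++T_z^*Y_+T_z$ and $\Xi_-=sY_-+T_zY_-T_z^*$. Then
\begin{gather}
-\cL G=G(\Xi_++\Xi_-)G\ge0, \label{3.6}\\
\cL N-(\partial_zN)M(\partial_zN)^*-(\partial_wN)M(\partial_wN)^*=DG\,\Xi_-GD\ge0. \label{3.7}
\end{gather}
\end{lemma}
\begin{proof}
One has $\partial_zG=GT_z^*G$, $\partial_{\bar z}G=GT_zG$, $\partial_wG=-\bar wG^2$, and $\partial_{\bar w}G=-wG^2$. Differentiating once more,
\[
-\cL G=G\big(2I-T_z^*GT_z-T_zGT_z^*-2sG\big)G .
\]
Now \eqref{3.6} follows from $I=T_z^*R_+T_z+sR_-=T_zR_-T_z^*+sR_+$. By \eqref{3.4},
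\[
(\partial_zN)M(\partial_zN)^*=DG\,T_z^*Y_+T_z\,GD,\qquad(\partial_wN)M(\partial_wN)^*=DG\,sY_+\,GD .
\]
Subtracting both from $\cL N=DG(\Xi_++\Xi_-)GD$ gives \eqref{3.7}.
\end{proof}

For an orthogonal projection $Q$, let $N_Q=I-QDGDQ$. This operator is positive and boundedly invertible. As $DGD$ need not be trace class, we renormalize $-\ln\det N_Q$ by setting
\begin{equation}\label{3.8}
v_Q=-\ln{\det}_2(N_Q)+\tr(QDG_0\Theta G_0DQ),\qquad\Theta=\delta G\delta-|z|^2-s .
\end{equation}
This is a smooth function of $(z,s)$. By \eqref{3.2}, the difference $G-G_0\Theta G_0$ is affine in $z,\bar z$ and independent of $s$. Hence
\begin{equation}\label{3.9}
G_0(\cL\Theta)G_0=\cL G,\qquad G_0(\partial_s\Theta)G_0=-G^2 .
\end{equation}
If $\gamma_j\in[0,1)$ are the eigenvalues of $QDGDQ$, then $-\ln\det_2(N_Q)$ is the sum of the nonnegative numbers $-\ln(1-\gamma_j)-\gamma_j$. Since $\delta G\delta\ge0$, it follows that
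\begin{equation}\label{3.10}
v_Q+(|z|^2+s)\|G_0DQ\|_2^2\ge\max\big(0,\ \ln\|N_Q^{-1}\|-1\big).
\end{equation}

\begin{lemma}\label{l3.3}
$(i)$ Each $v_Q$ is superharmonic on $\{w\ne0\}$. \\
$(ii)$ One has $-\cL v_I=\tr(Y_+\Xi_-)$ and $\partial_sv_I=-\tr(Y_+)$. \\
$(iii)$ If $P$ is a projection of finite rank, then $v_I-v_{I-P}-\ln\det(PMP|_{\ran(P)})$ is a continuous function of $z$ alone.
\end{lemma}
\begin{proof}
We use the rule $d\ln\det_2(N_Q)=\tr\big((N_Q^{-1}-I)\,dN_Q\big)$. By \eqref{3.6}, $\cL N_Q\in\cB_1$, and by \eqref{3.9}, applying $-\cL$ to the last term of $v_Q$ gives $\tr(\cL N_Q)$. Therefore
\begin{equation}\label{3.11}
-\cL v_Q=\tr\Big(N_Q^{-1}\Big[\cL N_Q-\sum_{\partial\in\{\partial_z,\partial_w\}}(\partial N_Q)N_Q^{-1}(\partial N_Q)^*\Big]\Big).
\end{equation}
With $P=I-Q$, the Schur complement formula for $M=N^{-1}$ reads
\begin{equation}\label{3.12}
M=QN_Q^{-1}Q+Z(PMP)Z^*,\qquad Z=P-N_Q^{-1}QNP .
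\end{equation}
Thus $M\ge QN_Q^{-1}Q$. Multiplying \eqref{3.7} by $Q$ on both sides now shows that the square bracket in \eqref{3.11} is nonnegative, which proves $(i)$. For $Q=I$, formulas \eqref{3.11}, \eqref{3.7}, and \eqref{3.4} give the first identity in $(ii)$.

Next, \eqref{3.9} and the resolvent identity give
\[
\partial_sv_Q=-\tr\big(N_Q^{-1}QDG^2DQ\big)=-\tr\big((T_zT_z^*+DPD+s)^{-1}-G\big).
\]
Taking $P=0$ completes the proof of $(ii)$. If $P$ has finite rank, then
\[
\partial_s(v_I-v_Q)=-\tr\big(R_+-(T_zT_z^*+DPD+s)^{-1}\big)=\partial_s\ln\det(I+PDR_+DP),
\]
which proves $(iii)$.
\end{proof}

We now apply Lemma \ref{lA.1}. For $x\in\cH$, the function $(x,Gx)$ is nonnegative and, by \eqref{3.6}, superharmonic. Its value at $(0,1)$ is at most $\|x\|^2$. Hence
\begin{gather}
(x,G(z,s)x)=O(\ln(1/s))\ \text{ as }s\downarrow0,\ \text{ for a.e.\ }z, \label{3.13}\\
\int_{|z|\le\rho}(x,G(z,s)x)\,d^2z\le c_\rho\ln(2/s)\|x\|^2,\qquad0<s\le1 . \label{3.14}
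\end{gather}
The null set in \eqref{3.13} depends on $x$.

By \eqref{3.10}, Lemma \ref{lA.1} also applies to $v_Q$. It provides a measure $\mu_Q\ge0$ on $\bbC$ whose absolutely continuous part has the density
\begin{equation}
\ell_Q(z)=\lim_{s\downarrow0}v_Q(z,s)/\ln(1/s)\quad\text{for a.e.\ }z .
\end{equation}
Both $G_0DQ_n$ and $Q_nDG_0DQ_n$ tend to zero in $\cB_2$, so $v_{Q_n}(0,1)\to0$. Thus \eqref{3.10} and Lemma \ref{lA.1}\,$(ii)$ yield
\begin{equation}\label{3.16}
\lim_{n\to\infty}\mu_{Q_n}(\{|z|\le\rho\})=0,\qquad\rho>0 .
\end{equation}

Finally, we write $v_+=v_I$, $\mu_+=\mu_I$, and $\ell_+=\ell_I$. The objects obtained by replacing $(T,z)$ with $(T^*,\bar z)$ are denoted by $v_-$, $\mu_-$, and $\ell_-$.

\section{Expressing $W_r(T-z)$ Through Generalized Zero Modes}\label{s4}

We first relate the Witten index to $\ell_\pm$. For bounded $T$, the existence statement and the last assertion of the next theorem also follow from the theory of the principal function.

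\begin{theorem}\label{t4.1}
Assume Hypothesis \ref{h3.1}. Then $W_r(T-z)$ exists and equals $\ell_-(z)-\ell_+(z)$ for a.e.\ $z\in\bbC$. If $\ell_+=\ell_-$ a.e., then $\Delta_r(T-z,\lambda)=0$ for all $z\in\bbC$ and $\lambda<0$.
\end{theorem}
\begin{proof}
The expression
\[
\tr(Y_+\Xi_-)=s\tr(Y_+Y_-)+\big\|Y_-^{1/2}T_z^*Y_+^{1/2}\big\|_2^2
\]
is unchanged when $(T,z)$ is replaced by $(T^*,\bar z)$. By Lemma \ref{l3.3}\,$(ii)$ and \eqref{3.5}, the function $u=v_+-v_-$ is therefore harmonic on $\{w\ne0\}$, and $s\,\partial_su=\Delta_r(T_z,-s)$. The first assertion follows from Lemma \ref{lA.1}\,$(iii)$.

By Lemma \ref{l3.3}\,$(iii)$, $|v_I-v_{Q_n}|\le n\ln(1/s)+O(1)$ as $s\downarrow0$, locally uniformly in $z$. Hence $\mu_+-\mu_{Q_n}$ is absolutely continuous by Lemma \ref{lA.1}\,$(i)$. In view of \eqref{3.16}, so is $\mu_+$, and likewise $\mu_-$.

Suppose that $\ell_+=\ell_-$ a.e. Then $\mu_+=\mu_-$, and $u$ extends to a harmonic function on $\bbR^4$. The mean of $v_\pm$ over the ball of radius $\rho$ about $(0,1)$ is at most $v_\pm(0,1)$. By \eqref{3.10}, the means of $|v_\pm|$, and hence of $|u|$, are $O(\rho^2)$ as $\rho\to\infty$. Thus $u$ is a polynomial of degree at most two, and $\partial_su$ is constant. As $s\to\infty$, $G(0,s)G_0^{-1}\to0$ strongly, so $\|G(0,s)D\|_2\to0$. By \eqref{3.4}, $\tr Y_+(0,s)\to0$, and the same holds for $Y_-$. The constant is therefore zero.
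\end{proof}

Let $\lambda_1(z,s)\ge\lambda_2(z,s)\ge\dots\ge1$ be the eigenvalues of $M$, defined by the min-max principle.

\begin{lemma}\label{l4.2}
For a.e.\ $z$ the limits $\beta_j(z)=\lim_{s\downarrow0}\ln\lambda_j(z,s)/\ln(1/s)$, $j\in\bbN$, exist. They lie in $[0,1]$, and $\sum_j\beta_j(z)=\ell_+(z)<\infty$.
\end{lemma}
\begin{proof}
Say that a function $f(s)>0$ \emph{has an exponent} if $\ln f(s)/\ln(1/s)$ converges as $s\downarrow0$. Fix $z$ such that $\ell_{I-P}(z)$ exists and is finite for each of the countably many projections $P$ onto the span of finitely many $\psi_i$. By Lemma \ref{l3.3}\,$(iii)$, every principal minor of $M$ has an exponent.

Let $\lambda_j^{(n)}$, $j\le n$, be the eigenvalues of $P_nMP_n$ on $\ran(P_n)$ in decreasing order, and let $\lambda_j^{(n)}=1$ for $j>n$. For $j\le n$, the product $\lambda_1^{(n)}\cdots\lambda_j^{(n)}$ agrees, up to a factor of at most $2^n$, with the sum of the principal $j\times j$ minors of $P_nMP_n$. Hence each $\lambda_j^{(n)}$ has an exponent $\beta_j^{(n)}$, and
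\begin{equation}\label{4.1}
\sum_j\beta_j^{(n)}=\ell_+(z)-\ell_{Q_n}(z).
\end{equation}
By interlacing, $\beta_j^{(n)}$ increases with $n$. So $\ell_{Q_n}$ decreases, and by \eqref{3.16} it tends to zero a.e.

In \eqref{3.12} one has $\|Z\|\le2\|N_Q^{-1}\|$, and therefore
\[
\lambda_j^{(n)}\le\lambda_j\le5\,\|N_{Q_n}^{-1}\|^2\,\lambda_j^{(n)} .
\]
By \eqref{3.10}, the upper and lower limits of $\ln\lambda_j/\ln(1/s)$ lie between $\beta_j^{(n)}$ and $\beta_j^{(n)}+2\ell_{Q_n}(z)$. Thus $\beta_j=\lim_n\beta_j^{(n)}$ exists, and \eqref{4.1} gives its sum by monotone convergence. Finally, $\beta_j\le1$ because $M\le1+\|C\|/s$.
\end{proof}

\begin{definition}\label{d4.3}
Let $K$ be a closed operator in $\cH$ and let $c>0$. A \emph{quasimode of order $c$} for $K$ is a family $e_s\in\dom(K)$, defined for small $s>0$, such that
\[
\|Ke_s\|^2+s\|e_s\|^2=O(s^c)\quad\text{as }s\downarrow0 .
\]
The space $\cN_c(K)\subseteq\bbC^{\bbN}$ of \emph{generalized zero modes of order $c$} consists of the sequences $\{\lim_{s\downarrow0}(\psi_i,e_s)\}_{i\in\bbN}$, where $e_s$ is a quasimode of order $c$ for which these limits exist.
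\end{definition}

The linear spaces $\cN_c(K)$ decrease with $c$, and for $c\le1$ they contain the coordinate sequences of all vectors in $\ker(K)$. The next two lemmas bound the number of zero modes from above and from below.

\begin{lemma}\label{l4.4}
Let $x_1,\dots,x_n\in\cH$, and let $z$ be a point at which Lemma \ref{l4.2} holds and \eqref{3.13} holds for each $x_j$. Suppose $e_{1,s},\dots,e_{n,s}$ are quasimodes of order $c$ for $T_z^*$ such that the matrix $\big((e_{i,s},x_j)\big)_{i,j}$ has an invertible limit as $s\downarrow0$. Then $\beta_n(z)\ge c$.
\end{lemma}
\begin{proof}
Let $e=\sum_i\alpha_ie_{i,s}$, with $\alpha$ a unit vector in $\bbC^n$, and put $q=\|T_z^*e\|^2+s\|e\|^2$. Then $q=O(s^c)$. Uniformly in $\alpha$ and small $s$,
\[
0<c_1\le\sum_j|(e,x_j)|^2\le\big(q+\|De\|^2\big)\sum_j(x_j,Gx_j).
\]
Hence $k=De$ satisfies $\|k\|^2\ge c_2/\ln(1/s)$. In particular, the vectors $De_{i,s}$ span an $n$-dimensional space. Since $\|k\|^4=|(e,Dk)|^2\le q\,(k,DR_+Dk)$, one has
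\[
(k,Mk)\ge c_3\,s^{-c}\,[\ln(1/s)]^{-1}\|k\|^2
\]
on this space. The min-max principle completes the proof.
\end{proof}

A bounded set $F\subset\bbC$ of positive measure will be called a \emph{gap set of type $(n,a,b)$}, where $n\in\bbN$ and $0<b<a$, if for some $s_0\in(0,1)$,
\begin{equation}\label{4.2}
\lambda_n(z,s)\ge s^{-a},\qquad\lambda_{n+1}(z,s)\le s^{-b},\qquad z\in F,\ 0<s\le s_0 .
\end{equation}
Up to a null set, $\{z\,|\,\beta_{n+1}(z)<b<a<\beta_n(z)\}$ is a countable union of such sets.

\begin{lemma}\label{l4.5}
Let $F$ be a gap set of type $(n,a,b)$, and let $E_s(z)$ be the spectral projection of $M(z,s)$ for its $n$ largest eigenvalues. Then $E_s(z)$ converges in norm, as $s\downarrow0$, to a measurable family of projections $E(z)$ of rank $n$, $z\in F$.

If $k(z)\in\ran(E(z))$ is bounded and measurable, then $e_s(z)=G(z,s)DE_s(z)k(z)$ is a quasimode of order $a$ for $T_z^*$. Moreover, there is a compact operator $J_k:\cH\to L^2(F)$ such that for each $x\in\cH$ and a.e.\ $z\in F$,
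\begin{equation}\label{4.3}
(J_kx)(z)=\lim_{s\downarrow0}(e_s(z),x),\qquad(J_kDx)(z)=(k(z),x).
\end{equation}
\end{lemma}
\begin{proof}
Put $\gamma=(a-b)/2$. All $O$-estimates in this proof are uniform on $F$. Let $s/2\le s'\le s\le s_0$, and let $f\in\ran(E_s)$ be a unit vector. By \eqref{4.2} and the monotonicity of $N$,
\[
(s')^b\|(I-E_{s'})f\|^2\le(f,N(z,s')f)\le(f,N(z,s)f)\le s^a .
\]
As $E_s$ and $E_{s'}$ have the same finite rank, $\|E_s-E_{s'}\|=\|(I-E_{s'})E_s\|=O(s^\gamma)$. Summing over dyadic scales shows that the limit $E$ exists and that $\|E_s-E\|=O(s^\gamma)$. Consequently,
\begin{equation}\label{4.4}
\|N^{1/2}k\|\le\|N^{1/2}E_sk\|+\|k-E_sk\|=O(s^\gamma).
\end{equation}
For every $f\in\cH$, the vector $e=GDf$ satisfies
\begin{equation}\label{4.5}
\|T_z^*e\|^2+s\|e\|^2=(f,DGDf)-\|DGDf\|^2\le(f,Nf).
\end{equation}
Taking $f=E_sk$ shows that $e_s$ is a quasimode of order $a$.

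Define $(J^sx)(z)=(G(z,s)Dk(z),x)$. Since $GDk$ is bounded on $F$, the operator $J^s:\cH\to L^2(F)$ is Hilbert--Schmidt. From \eqref{4.4}, \eqref{4.5}, and $s\|Gx\|^2\le(x,Gx)$ one obtains
\begin{equation}\label{4.6}
|\partial_s(J^sx)(z)|\le\|GDk\|\,\|Gx\|\le O(s^{\gamma-1})\,(x,Gx)^{1/2}.
\end{equation}
By \eqref{3.14}, $\|\partial_sJ^s\|=O\big(s^{\gamma-1}[\ln(2/s)]^{1/2}\big)$, which is integrable at zero. Hence $J^s$ converges in norm to a compact operator $J_k$. By \eqref{3.13} and \eqref{4.6}, $J^sx\to J_kx$ also pointwise a.e. Since $\|G^{1/2}D\|\le1$,
\[
|(e_s,x)-J^sx|\le\|k-E_sk\|\,(x,Gx)^{1/2}\to0\quad\text{a.e.}
\]
This proves the first identity in \eqref{4.3}. The second follows from $J^sDx=(k-Nk,x)$ and \eqref{4.4}.
\end{proof}

\begin{theorem}\label{t4.6}
Assume Hypothesis \ref{h3.1}. For a.e.\ $z\in\bbC$, the spaces $\cN_c(T-z)$ and $\cN_c((T-z)^*)$ are finite-dimensional for all $c>0$, their dimensions are integrable over $c\in(0,1)$, and \eqref{1.3} holds.
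\end{theorem}
\begin{proof}
By Theorem \ref{t4.1}, Lemma \ref{l4.2}, and symmetry, it suffices to show that for a.e.\ $z$,
\begin{equation}\label{4.7}
\#\{j\,|\,\beta_j(z)>c\}\le\dim\cN_c(T_z^*)\le\#\{j\,|\,\beta_j(z)\ge c\},\qquad c>0 .
\end{equation}
Any $n$ linearly independent sequences remain independent when restricted to $n$ suitable coordinates. So the upper bound follows from Lemma \ref{l4.4}, with the $x_j$ chosen among the $\psi_i$.

For the lower bound, let $F$ be a gap set of type $(n,a,b)$, and apply Lemma \ref{l4.5} to the vectors $k_i(z)=E(z)\psi_i$, $i\in\bbN$, which span $\ran(E(z))$. For a.e.\ $z\in F$ one obtains a linear map
\[
\ran(E(z))\to\cN_a(T_z^*),\qquad k\mapsto\Big\{\lim_{s\downarrow0}(\psi_m,GDE_sk)\Big\}_{m\in\bbN}.
\]
We check that it is injective. By \eqref{4.3} and the boundedness of $J_{k_i}$,
\[
(k_i(z),\psi_l)=\lim_{p\to\infty}\sum_{m\le p}(\psi_m,D\psi_l)\,(J_{k_i}\psi_m)(z)
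\]
in $L^2(F)$. Along a subsequence this holds a.e.\ for all $i,l$ simultaneously. At such a point $z$, a linear combination $k$ of the $k_i(z)$ that is mapped to zero satisfies $(k,\psi_l)=0$ for all $l$. Thus $\dim\cN_a(T_z^*)\ge n$ a.e.\ on $F$.

Discarding countably many null sets, we conclude that $\dim\cN_a(T_z^*)\ge n$ whenever $\beta_{n+1}(z)<b<a<\beta_n(z)$ with $a,b$ rational. If the left side of \eqref{4.7} equals $n\ge1$, it remains to choose rational numbers with $c<b<a<\beta_n(z)$.
\end{proof}

\section{Hyperinvariant Subspaces}\label{s5}

The following criterion does not involve $T$ and is independent of the preceding sections.

\begin{theorem}\label{t5.1}
Let $\cH$ be separable and infinite-dimensional, let $\cA\subseteq\cB(\cH)$ be an algebra containing $I$, and let $J:\cH\to L^2(F)$ be a nonzero compact operator, where $F\subset\bbC$ has finite measure. Suppose there is $n_0\in\bbN$ such that for all finite families $S_i\in\cA$ and $x_j\in\cH$,
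\begin{equation}\label{5.1}
\operatorname{rank}\big((JS_ix_j)(z)\big)_{i,j}\le n_0\quad\text{for a.e.\ }z\in F .
\end{equation}
Then $\cA$ has a nontrivial closed invariant subspace.
\end{theorem}

We begin the proof with two reductions. Fix $\theta=1/256$. The unit ball of $\cA$ is separable in the weak operator topology. So there is a countable multiplicative semigroup $\cA_0\subseteq\cA$, containing $I$, whose linear span is weakly dense in $\cA$. It suffices to find an invariant subspace for $\cA_0$. To \emph{shrink} a set means to pass to a subset of positive measure.

\smallskip

{\it Reduction to a full matrix algebra.} For $S\in\cA_0$ let $r_S(z)=\{(JS\psi_i)(z)\}_{i\in\bbN}$, using Borel representatives. By \eqref{5.1}, the dimension of $\spn\{r_S(z)\,|\,S\in\cA_0\}$ is at most $n_0$ a.e. After shrinking $F$ it is a constant $n\ge1$. Among all pairs $(J,F)$, with $J$ compact and $0<|F|<\infty$, for which this dimension is a.e.\ a finite positive constant, we choose one with $n$ minimal.

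One has $r_I\ne0$ a.e., since $\chi_\Omega J=0$ would make every $r_S$ vanish on $\Omega$. After shrinking $F$ there are thus $S_1=I,S_2,\dots,S_n\in\cA_0$ such that the $r_{S_j}(z)$ form a basis of the above span. Define the compact operator
\[
\bJ=(JS_1,\dots,JS_n):\cH\to L^2(F;\bbC^n).
\]
The vectors $(\bJ\psi_i)(z)$ span $\bbC^n$. Expanding $r_{S_jS}(z)$ in the basis gives, for each $S\in\cA_0$, a unique measurable matrix function $\Phi_S$ with
\begin{equation}\label{5.2}
\bJ Sx=\Phi_S\,\bJ x\quad\text{a.e.}
\end{equation}
This holds first for $x=\psi_i$, and then for all $x\in\cH$ by convergence in measure. Uniqueness gives $\Phi_{SS'}=\Phi_S\Phi_{S'}$ a.e.

We claim that the matrices $\Phi_S(z)$ span $\bbC^{n\times n}$ for a.e.\ $z$. Otherwise, by Burnside's theorem, for $z$ in a set of positive measure there is a unit row vector $\varphi(z)$ with $\dim\spn\{\varphi(z)\Phi_S(z)\,|\,S\in\cA_0\}<n$. This is a Borel condition on $(z,\varphi)$, so $\varphi$ can be chosen Lebesgue measurable \cite[Theorem~18.1]{Ke95}. After shrinking the set, the compact operator $\varphi\bJ$ contradicts the minimality of $n$.

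Removing countably many sets of small total measure from $F$, we may assume that each $\Phi_S$ is bounded. Shrinking further, we may assume that $n^2$ of these functions stay as close as we please to a fixed basis of $\bbC^{n\times n}$. Taking linear combinations, we obtain a constant $K_0\ge1$ with the following property. For every unitary matrix $V$ there is $U\in\spn(\cA_0)$ with
\begin{equation}\label{5.3}
\|U\|\le K_0,\qquad\bJ U=\Phi_U\bJ,\qquad\|\Phi_U(z)-V\|\le\theta\ \text{ on }F .
\end{equation}

\smallskip

{\it Removal of point evaluations.} Suppose $\sum_i|(J\psi_i)(z)|^2<\infty$ on a set of positive measure. There one has vectors $e_z\in\cH$ such that $(Jx)(z)=(e_z,x)$ a.e., for each $x$. For a.e.\ such $z$, $r_S(z)=\{(S^*e_z,\psi_i)\}_{i\in\bbN}$ for all $S\in\cA_0$. Hence $\spn\{S^*e_z\,|\,S\in\cA_0\}$ has dimension $n$, and its orthogonal complement is a nontrivial invariant subspace for $\cA_0$.

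We may therefore assume that $\sum_i|(J\psi_i)(z)|^2=\infty$ a.e. Given $L>0$, any subset of $F$ of positive measure can then be shrunk to a set $\Sigma$ on which, for some $m$, the vector $(J\psi_1,\dots,J\psi_m)$ is within distance $1$ of a constant vector of length at least $L+1$. Integrating this vector over $\Omega$ gives
\begin{equation}\label{5.4}
\|J^*\chi_\Omega\|\ge L|\Omega|\quad\text{for all }\Omega\subseteq\Sigma .
\end{equation}

Both reductions are in force in the next two lemmas.

\begin{lemma}\label{l5.2}
There is a constant $K$ with the following property. Let $\Sigma\subseteq F$ have positive measure, let $\zeta\in\bbC^n$ be a unit vector, and let $\eta>0$. Then there are $\Omega\subseteq\Sigma$ of positive measure, $u\in\cH$, and $\kappa>0$ such that
\begin{equation}\label{5.5}
|\bJ u-\zeta|\le3\theta\ \text{ on }\Omega,\qquad\|u\|\le\frac1\kappa,\qquad\|\bJ u\|\le\frac\eta\kappa,\qquad\|J^*\chi_\Omega\|\le K\kappa|\Omega| .
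\end{equation}
\end{lemma}
\begin{proof}
Put $\eta'=\eta/(2+4\|\bJ\|)$. By compactness, $\|\bJ Q_m\|\le\eta'$ for some $m$. Shrink $\Sigma$ so that $\sum_{i\le m}|\bJ\psi_i|^2\le L_0^2$ on $\Sigma$ for some $L_0>0$, and then so that \eqref{5.4} holds with $L=L_0/\eta'$. Define
\[
\Lambda=\sup\big\{|\Omega'|^{-1/2}\|\bJ^*(\chi_{\Omega'}\zeta')\|\ \big|\ \Omega'\subseteq\Sigma,\ |\Omega'|>0,\ |\zeta'|=1\big\}\in(0,\|\bJ\|].
\]
Choose $\Omega'$ and $\zeta'$ for which this expression is at least $\Lambda/2$. Put $g=\bJ^*(\chi_{\Omega'}\zeta')$ and $u_0=g/\|g\|$. Since $J$ is the first component of $\bJ$, one has $\|g\|\ge\|J^*\chi_{\Omega'}\|/2\ge L|\Omega'|/2$, whereas $\|P_mg\|\le L_0|\Omega'|$. Thus $\|P_mu_0\|\le2\eta'$, and
\begin{equation}\label{5.6}
\|\bJ u_0\|\le\eta/2 .
\end{equation}

Let $\kappa_0=\Lambda|\Omega'|^{-1/2}$, let $f=\bJ u_0/\kappa_0$, and let $\tau$ be normalized Lebesgue measure on $\Omega'$. The definitions of $\Lambda$ and $u_0$ give
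\begin{equation}\label{5.7}
\Big|\int_{\Omega'}f\,d\tau\Big|\ge\frac12,\qquad\Big|\int_Xf\,d\tau\Big|\le\tau(X)^{1/2}\quad\text{for all }X\subseteq\Omega' .
\end{equation}
Splitting $X$ according to the sign of each of the $2n$ real components of $f$ in turn, one finds $\int_X|f|\,d\tau\le4n\,\tau(X)^{1/2}$. For $X=\{|f|>32n\}$ this gives $\tau(X)^{1/2}\le1/8$. So this set contributes at most $1/8$ to the first integral in \eqref{5.7}, while $\{|f|<1/4\}$ contributes at most $1/4$. Using \eqref{5.7} again,
\[
\tau(\{1/4\le|f|\le32n\})\ge1/64 .
\]
Cover the shell $\{c\in\bbC^n\,|\,1/4\le|c|\le32n\}$ by $n_1$ balls with centers $c$ in the shell and radii $\theta|c|$. Here $n_1$ depends only on $n$. For one of these centers, $|f-c|\le\theta|c|$ on a set $\Omega\subseteq\Omega'$ with $|\Omega|\ge|\Omega'|/(64n_1)$.

Choose a unitary matrix $V$ with $Vc=|c|\zeta$, let $U$ be as in \eqref{5.3}, and set
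\[
u=\frac{Uu_0}{|c|\kappa_0},\qquad\kappa=\frac{|c|\kappa_0}{K_0}.
\]
Then $\bJ u=\Phi_Uf/|c|$, so $|\bJ u-\zeta|\le\theta(1+\theta)+\theta\le3\theta$ on $\Omega$. The next two estimates in \eqref{5.5} follow from \eqref{5.3} and \eqref{5.6}. Finally,
\[
\|J^*\chi_\Omega\|\le\Lambda|\Omega|^{1/2}\le8n_1^{1/2}\kappa_0|\Omega|\le32n_1^{1/2}K_0\,\kappa|\Omega| . \qedhere
\]
\end{proof}

For $x\in\cH$ and $h\in L^2(F)$, put $\sigma(x,h)=\int_F|\bJ x|\,|h|\,d^2z$.

\begin{lemma}\label{l5.3}
Let $x\in\cH$, $h\in L^2(F)$, and $\sigma=\sigma(x,h)$. There are $\tilde x\in\cH$ and $\tilde h\in L^2(F)$ with
\begin{equation}\label{5.8}
\sigma(\tilde x,\tilde h)\le\sigma/2,\qquad\|\tilde x-x\|^2\le8\sigma,\qquad\|J^*\tilde h-J^*h\|^2\le8K^2\sigma .
\end{equation}
\end{lemma}
\begin{proof}
We may assume $\sigma>0$. Write $f=\bJ x$. Choose $L$ so that the integral of $|f||h|$ outside the set $F_1=\{L^{-1}\le|f|,|h|\le L\}$ is at most $\theta\sigma$. Then choose $\eta>0$ with
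\[
4\eta^2L^2\le\theta,\qquad2(2\sigma)^{1/2}\eta\|h\|\le\theta\sigma .
\]
By Lemma \ref{l5.2}, every subset of $F_1$ of positive measure contains a set $\Omega_j$ of positive measure with two properties. First, there are constants $f_j\in\bbC^n$ and $h_j\in\bbC$, with moduli in $[L^{-1},L]$, such that
\[
|f-f_j|\le\theta|f_j|,\qquad|h-h_j|\le\theta|h_j|\quad\text{on }\Omega_j .
\]
Second, \eqref{5.5} holds on $\Omega_j$ for $\zeta=f_j/|f_j|$ and some $u_j$, $\kappa_j$. A maximal disjoint family of such sets is countable and covers $F_1$ up to a null set. We keep finitely many of them, so that the integral of $|f||h|$ over $F_0=F\setminus\bigcup_j\Omega_j$ is at most $2\theta\sigma$. Put
\[
\sigma_j=|\Omega_j||f_j||h_j|,\qquad p_j=|\Omega_j|\kappa_j^2|h_j|/|f_j| .
\]
Then $\sum_j\sigma_j\le2\sigma$. By \eqref{5.5}, $(1-3\theta)^2|\Omega_j|\le\eta^2/\kappa_j^2$, and hence $0<p_j\le4\eta^2L^2\le\theta$.

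Let $\epsilon_j\in\{0,1\}$ be independent random variables with means $p_j$, and define
\begin{equation}
\tilde x=x-\sum_j(\epsilon_j-p_j)|f_j|u_j,\qquad\tilde h=h+\sum_j\frac{\epsilon_j-p_j}{p_j}\,h_j\chi_{\Omega_j}.
\end{equation}
The summands are independent and have mean zero. So \eqref{5.5} gives
\begin{align}
\bbE\|\tilde x-x\|^2&\le\sum_jp_j|f_j|^2\kappa_j^{-2}=\sum_j\sigma_j\le2\sigma, \label{5.10}\\
\bbE\|J^*\tilde h-J^*h\|^2&\le K^2\sum_jp_j^{-1}|h_j|^2\kappa_j^2|\Omega_j|^2=K^2\sum_j\sigma_j\le2K^2\sigma . \label{5.11}
\end{align}
Similarly, the function $g=\big(\sum_jp_j|f_j|^2|\bJ u_j|^2\big)^{1/2}$ satisfies $\|g\|^2\le2\sigma\eta^2$.

We estimate $\bbE\big(|\bJ\tilde x||\tilde h|\big)$ pointwise. On $F_0$ one has $\tilde h=h$, so this expectation is at most $(|f|+g)|h|$. On $\Omega_j$ one has $\tilde h=h-h_j+\epsilon_jh_j/p_j$ and $\bJ\tilde x=a_j-b_j$, where
\[
a_j=f-(\epsilon_j-p_j)|f_j|\bJ u_j,\qquad b_j=\sum_{i\ne j}(\epsilon_i-p_i)|f_i|\bJ u_i .
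\]
There $b_j$ is independent of $\tilde h$, $\bbE|b_j|\le g$, and $\bbE|\tilde h|\le(1+\theta)|h_j|\le2|h|$. Hence $\bbE(|b_j||\tilde h|)\le2g|h|$.

If $\epsilon_j=1$, which has probability $p_j$, then $|\tilde h|\le2|h_j|/p_j$ and
\[
|a_j|\le|f-f_j|+\big|f_j-|f_j|\bJ u_j\big|+p_j|f_j||\bJ u_j|\le6\theta|f_j| .
\]
If $\epsilon_j=0$, then $|\tilde h|\le\theta|h_j|$ and $|a_j|\le2|f_j|$. Thus $\bbE(|a_j||\tilde h|)\le14\theta|f_j||h_j|$ on $\Omega_j$. Integrating over $F$,
\begin{equation}\label{5.12}
\bbE\,\sigma(\tilde x,\tilde h)\le2\theta\sigma+28\theta\sigma+2\|g\|\|h\|\le31\theta\sigma\le\sigma/8 .
\end{equation}
By \eqref{5.10}--\eqref{5.12} and Markov's inequality, each of the three estimates in \eqref{5.8} fails with probability at most $1/4$. So some outcome satisfies all three.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5.1}]
Fix a unit vector $x_0$ and a set of positive measure on which $|\bJ x_0|$ is bounded by some $L_0$. Given $L>0$, shrink this set to a set $\Sigma$ satisfying \eqref{5.4}, and put $h_0=\chi_\Sigma/\|J^*\chi_\Sigma\|$. Then $\|J^*h_0\|=1$ and $\sigma(x_0,h_0)\le L_0/L$.

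Repeated use of Lemma \ref{l5.3} gives $x_m$ and $h_m$ with $\sigma(x_m,h_m)\le2^{-m}L_0/L$. By \eqref{5.8}, $x_m$ and $J^*h_m$ converge in norm to vectors $x$ and $y$, and
\[
\|x-x_0\|+\|y-J^*h_0\|\le10(1+K)(L_0/L)^{1/2}.
\]
For large $L$, both $x$ and $y$ are nonzero. For $S\in\cA_0$, \eqref{5.2} gives
\[
|(y,Sx)|=\lim_{m\to\infty}|(h_m,JSx_m)|\le\|\Phi_S\|_\infty\lim_{m\to\infty}\sigma(x_m,h_m)=0 .
\]
The closed span of $\cA_0x$ is invariant, contains $x$, and is orthogonal to $y$.
\end{proof}

We can now prove the principal result of this paper.

\begin{theorem}\label{t5.4}
Assume Hypothesis \ref{h3.1}, and suppose that $\Delta_r(T-z_0,\lambda_0)\ne0$ for some $z_0\in\bbC$ and $\lambda_0<0$. Then $T$ has a nontrivial hyperinvariant subspace. In particular, this holds if $\xi(\,\cdot\,;TT^*,T^*T)$ is not zero a.e., and if $W_r(T)$ exists and is nonzero.
\end{theorem}
\begin{proof}
Let $\cA=\{S\in\cB(\cH)\,|\,ST\subseteq TS\}$. The corresponding algebra for $T^*$ consists of the adjoints of the elements of $\cA$, so $T$ and $T^*$ may be interchanged. By Theorem \ref{t4.1} we may thus assume that $\ell_+>0$ on a set of positive measure. By Lemma \ref{l4.2}, $\beta_1>0$ and $\beta_j\to0$ a.e.\ on this set. Hence there is a gap set $F$ of some type $(n,a,b)$.

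Choose $i$ such that $k(z)=E(z)\psi_i$ does not vanish a.e.\ on $F$, and let $e_s(z)$ and $J=J_k$ be as in Lemma \ref{l4.5}. Then $J$ is compact, and it is nonzero by \eqref{4.3}. If $S\in\cA$, then $S^*T_z^*\subseteq T_z^*S^*$. So $S^*e_s(z)$ is again a quasimode of order $a$ for $T_z^*$, and
\[
(JSx)(z)=\lim_{s\downarrow0}(S^*e_s(z),x)\quad\text{for a.e.\ }z\in F .
\]
If a matrix as in \eqref{5.1} had rank greater than $n$ on a set of positive measure, Lemma \ref{l4.4} would give $\beta_{n+1}\ge a$ a.e.\ on that set. This contradicts \eqref{4.2}. Thus \eqref{5.1} holds with $n_0=n$, and Theorem \ref{t5.1} applies.

The last assertion follows from the definition of $W_r(T)$, from \eqref{1.2}, and from the uniqueness theorem for the Stieltjes transform.
\end{proof}

\begin{remark}
The proof uses only that $\ell_++\ell_-$ does not vanish a.e. It therefore also covers operators whose zero modes for $T-z$ and $(T-z)^*$ are present but cancel in \eqref{1.3}. \hfill$\diamond$
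\end{remark}

\section{Hyponormal Operators and the Model Operator}\label{s6}

We illustrate the results, beginning with bounded operators. Recall that $T\in\cB(\cH)$ is \emph{finitely multicyclic} if the vectors $r(T)x_j$ span a dense subspace for some finite set $\{x_j\}$, where $r$ runs through the rational functions with poles off the spectrum of $T$.

\begin{corollary}\label{c6.1}
Let $T\in\cB(\cH)$ not be a multiple of $I$. Then $T$ has a nontrivial hyperinvariant subspace in each of the following cases: \\
$(i)$ $T^*T-TT^*\in\cB_1$ and $\tr(T^*T-TT^*)\ne0$. \\
$(ii)$ $T$ is hyponormal and $T^*T-TT^*\in\cB_1$. \\
$(iii)$ $T$ is hyponormal and finitely multicyclic.
\end{corollary}
\begin{proof}
In case $(i)$, Hypothesis \ref{h3.1} holds, and at $z=0$,
\[
s\,\Delta_r(T,-s)=-\tr\big((sR_+)\,C\,(sR_-)\big)\to-\tr(C)\ne0\quad\text{as }s\to\infty .
\]
So Theorem \ref{t5.4} applies. In case $(ii)$, either $(i)$ holds or $T$ is normal, and the spectral subspaces of a normal operator are hyperinvariant by Fuglede's theorem. Case $(iii)$ reduces to $(ii)$, because a finitely multicyclic hyponormal operator has trace class self-commutator by the Berger--Shaw theorem \cite{BS73}.
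\end{proof}

\begin{remark}\label{r6.2}
Let $T\in\cB(\cH)$ have trace class self-commutator. By \cite{HH73} and \cite{CP77}, there is a compactly supported $g_T\in L^1(\bbC)$, the principal function, such that
\[
\tr[p(T,T^*),q(T,T^*)]=\frac1\pi\int_\bbC(\bar\partial p\,\partial q-\partial p\,\bar\partial q)\,g_T\,d^2\zeta
\]
for polynomials $p,q$, with any ordering of the factors. Apply this to the identity $(T_z^*T_z)^m-(T_zT_z^*)^m=[T_z^*,T_z(T_z^*T_z)^{m-1}]$ and sum the Neumann series. For large $s$, and then for all $s>0$ by analyticity, one obtains
\[
\Delta_r(T-z,-s)=-\frac s\pi\int_\bbC\frac{g_T(\zeta)\,d^2\zeta}{(|\zeta-z|^2+s)^2}.
\]
Thus $W_r(T-z)=-g_T(z)$ a.e., and Theorem \ref{t5.4} applies whenever $g_T\neq0$. \hfill$\diamond$
\end{remark}

Next, let $\DA=(d/dt)+\boldsymbol A$ in $L^2(\bbR;\cH)$, with $A(t)=A_-+B(t)$, satisfy the hypotheses of \cite[Sect.~3]{CGLS16}. As shown there, $\DA^{}$ and $\DA^*$ have the same domain. The operators $\bsH_1=\DA^*\DA^{}$ and $\bsH_2=\DA^{}\DA^*$ have the same domain as $\bsH_0=-(d/dt)^2+\boldsymbol A_-^2$, and $\bsH_2-\bsH_1=2\bsB'$. By assumption, $\bsB'$ is bounded and $|\bsB'|^{1/2}(\bsH_0+I)^{-1}\in\cB_2$. This is Hypothesis \ref{h3.1} with $C=-2\bsB'$, and we obtain the following.

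\begin{corollary}\label{c6.3}
Formula \eqref{1.3} holds for $T=\DA$. If $\xi(\,\cdot\,;\bsH_2,\bsH_1)$ is not zero a.e., then $\DA$ has a nontrivial hyperinvariant subspace.
\end{corollary}

Consider finally the $(1+1)$-dimensional example
\[
\DA=\partial_t-i\partial_x+\vartheta(t)\phi(x)\quad\text{in }L^2(\bbR^2).
\]
Here $\vartheta$ and $\phi$ are real, bounded, and Lipschitz, $\vartheta',\phi\in L^1(\bbR)$, $\vartheta(-\infty)=0$, and $\vartheta(\infty)=1$. By \cite[Sect.~6]{CGLS16}, these assumptions imply the hypotheses above, and $W_r(\DA)=(2\pi)^{-1}\int_\bbR\phi\,dx$. Conjugation by plane waves shows that all the operators $\DA-z$ are unitarily equivalent. Theorem \ref{t4.6} therefore expresses this real number as a count of zero modes: for a.e.\ $z\in\bbC$,
\begin{equation}
\frac1{2\pi}\int_\bbR\phi(x)\,dx=\int_0^1\big[\dim\cN_c(\DA-z)-\dim\cN_c(\DA^*-\bar z)\big]\,dc .
\end{equation}

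\appendix
\section{Superharmonic Functions Near a Plane in $\bbR^4$}\label{sA}

This appendix supplies the potential theory used above. The removability of closed polar sets, the Riesz decomposition, and Harnack's inequality can be found in \cite{AG01}.

\begin{lemma}\label{lA.1}
Let $v$ be a smooth function on $\bbC\times(0,\infty)$ that is bounded below on bounded sets, and suppose that $v(z,|w|^2)$ is superharmonic on $\{w\ne0\}$. Then it extends superharmonically to $\bbC^2$, and there is a Radon measure $\mu_v\ge0$ on $\bbC$ for which the following hold. Here $\ell_v$ is the density of the absolutely continuous part of $\mu_v$. \\[1mm]
$(i)$ As $s\downarrow0$, the functions $v(\,\cdot\,,s)/\ln(1/s)$ converge a.e.\ to $\ell_v$, and they converge vaguely, as measures, to $\mu_v$. \\[1mm]
$(ii)$ Let $\rho\ge2$ and $m_\rho=\inf\{v(z,s)\,|\,|z|^2+s<9\rho^2\}$. Then for $0<s\le1$,
\[
\mu_v(\{|z|\le\rho\})+\frac1{\ln(2/s)}\int_{|z|\le\rho}(v(z,s)-m_\rho)\,d^2z\le c_\rho\,(v(0,1)-m_\rho),
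\]
where $c_\rho$ depends only on $\rho$. \\[1mm]
$(iii)$ Let $\tilde v$ be a second such function, with $u=v-\tilde v$ harmonic on $\{w\ne0\}$. Then $s\,\partial_su(z,s)\to\ell_{\tilde v}(z)-\ell_v(z)$ as $s\downarrow0$ for a.e.\ $z$. If $\mu_v=\mu_{\tilde v}$, then $u$ extends harmonically to $\bbC^2$.
\end{lemma}
\begin{proof}
The plane $\{w=0\}$ is closed and polar, so $v$ extends superharmonically. Let $\nu$ be its Riesz measure, normalized with respect to the kernel $|X-Y|^{-2}$ on $\bbR^4$. Define $\mu_v$ to be $\pi$ times the restriction of $\nu$ to the plane.

Apply the Riesz decomposition to $v-m_\rho\ge0$ in the ball $|X|<3\rho$, and evaluate at $X_0=(0,1)$. The Green function of this ball with pole $X_0$ has a positive lower bound on $|Y|\le2\rho$. Together with Harnack's inequality, this gives
\begin{gather}
v(X)=\int_{|Y|<2\rho}\frac{d\nu(Y)}{|X-Y|^2}+h(X),\qquad|X|<2\rho, \label{A.1}\\
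\nu(\{|Y|<2\rho\})+\sup_{|X|\le3\rho/2}|h(X)-m_\rho|\le c_\rho'\,(v(0,1)-m_\rho), \label{A.2}
\end{gather}
with $h$ harmonic.

Write $X=(z,w)$, $Y=(\zeta,\omega)$, $d=|z-\zeta|$, and $r=|\omega|$. All terms in \eqref{A.1} are invariant under rotations of $w$. So the kernel may be replaced by its mean over $\arg(w)$, which is
\[
k_s(d,r)=\big[(d^2+(s^{1/2}-r)^2)(d^2+(s^{1/2}+r)^2)\big]^{-1/2}.
\]
One has
\[
k_s(d,r)\le\frac1{d\,(d^2+s)^{1/2}},\qquad k_s(d,0)=\frac1{d^2+s},\qquad k_s(d,r)\le\frac2{r^2}\ \text{ for }s\le r^2/4 .
\]
The integral of the first bound over any disc of radius $\rho$ is at most $2\pi\operatorname{arsinh}(\rho s^{-1/2})$. With \eqref{A.2} this proves $(ii)$.

After division by $\pi\ln(1/s)$, both $d^{-1}(d^2+s)^{-1/2}$ and $(d^2+s)^{-1}$ are radially decreasing approximate identities on bounded subsets of the plane. Their convolutions with a finite measure of compact support therefore converge vaguely to that measure, and a.e.\ to the density of its absolutely continuous part.

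Now fix $\varepsilon>0$ and split the measure in \eqref{A.1} according to $r=0$, $0<r\le\varepsilon$, and $r>\varepsilon$. The first part produces the limits claimed in $(i)$. The third part, like $h$, stays bounded as $s\downarrow0$. The contribution of the second part to the upper limits is at most $\pi$ times its projection onto the $\zeta$-plane, or a.e.\ the density of this measure. Its total mass tends to zero as $\varepsilon\downarrow0$. This proves $(i)$.

Under the assumption of $(iii)$, the two Riesz measures agree off the plane. Hence, for $|X|<2\rho$,
\[
u(z,s)=\frac1\pi\int_{|\zeta|<2\rho}\frac{d(\mu_v-\mu_{\tilde v})(\zeta)}{|z-\zeta|^2+s}+h_1(z,w)
\]
with $h_1$ harmonic. This proves the last assertion. Finally, $s\,\partial_sh_1=\frac12w\cdot\nabla_wh_1\to0$, and $s/(\pi(d^2+s)^2)$ is a radially decreasing approximate identity. This gives the limit of $s\,\partial_su$.
\end{proof}

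\begin{thebibliography}{CGLNSZ23}

\bibitem[AG01]{AG01} D.\ H.\ Armitage and S.\ J.\ Gardiner, {\it Classical Potential Theory}, Springer, London, 2001.

\bibitem[ADHM78]{ADHM78} M.\ F.\ Atiyah, V.\ G.\ Drinfeld, N.\ J.\ Hitchin, and Yu.\ I.\ Manin, {\it Construction of instantons}, Phys.\ Lett.\ A {\bf 65} (1978), 185--187.

\bibitem[Be78]{Be78} C.\ A.\ Berger, {\it Sufficiently high powers of hyponormal operators have rationally invariant subspaces}, Integral Equations Operator Theory {\bf 1} (1978), 444--447.

\bibitem[BS73]{BS73} C.\ A.\ Berger and B.\ I.\ Shaw, {\it Selfcommutators of multicyclic hyponormal operators are always trace class}, Bull.\ Amer.\ Math.\ Soc.\ {\bf 79} (1973), 1193--1199.

\bibitem[BGGSS87]{BGGSS87} D.\ Boll\'e, F.\ Gesztesy, H.\ Grosse, W.\ Schweiger, and B.\ Simon, {\it Witten index, axial anomaly, and Krein's spectral shift function in supersymmetric quantum mechanics}, J.\ Math.\ Phys.\ {\bf 28} (1987), 1512--1525.

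\bibitem[Br78]{Br78} S.\ W.\ Brown, {\it Some invariant subspaces for subnormal operators}, Integral Equations Operator Theory {\bf 1} (1978), 310--333.

\bibitem[Br87]{Br87} S.\ W.\ Brown, {\it Hyponormal operators with thick spectra have invariant subspaces}, Ann.\ of Math.\ {\bf 125} (1987), 93--103.

\bibitem[CGLNSZ23]{CGLNSZ23} A.\ Carey, F.\ Gesztesy, G.\ Levitina, R.\ Nichols, F.\ Sukochev, and D.\ Zanin, {\it The limiting absorption principle for massless Dirac operators, properties of spectral shift functions, and an application to the Witten index of non-Fredholm operators}, Mem.\ Eur.\ Math.\ Soc., 2023; arXiv:2105.03024.

\bibitem[CGLS16]{CGLS16} A.\ Carey, F.\ Gesztesy, G.\ Levitina, and F.\ Sukochev, {\it On the index of a non-Fredholm model operator}, Oper.\ Matrices {\bf 10} (2016), 881--914.

\bibitem[CGPST17]{CGPST17} A.\ Carey, F.\ Gesztesy, D.\ Potapov, F.\ Sukochev, and Yu.\ Tomilov, {\it On the Witten index in terms of spectral shift functions}, J.\ Anal.\ Math.\ {\bf 132} (2017), 1--61.

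\bibitem[CLPS22]{CLPS22} A.\ Carey, G.\ Levitina, D.\ Potapov, and F.\ Sukochev, {\it The Witten index and the spectral shift function}, Rev.\ Math.\ Phys.\ {\bf 34} (2022); arXiv:2101.06812.

\bibitem[CP77]{CP77} R.\ W.\ Carey and J.\ D.\ Pincus, {\it Mosaics, principal functions, and mean motion in von Neumann algebras}, Acta Math.\ {\bf 138} (1977), 153--218.

\bibitem[CP86]{CP86} R.\ W.\ Carey and J.\ D.\ Pincus, {\it Index theory for operator ranges and geometric measure theory}, Proc.\ Sympos.\ Pure Math.\ {\bf 44} (1986), 149--161.

\bibitem[CG]{CG} Clemente and Gallardo-Guti\'errez, {\it Hyperinvariant subspaces of hyponormal operators: a constructive decomposition approach}, Theorem 2.6, as cited in \cite{Pa26}.

\bibitem[Do84]{Do84} S.\ K.\ Donaldson, {\it Instantons and geometric invariant theory}, Comm.\ Math.\ Phys.\ {\bf 93} (1984), 453--460.

\bibitem[FK26]{FK26} O.\ F\"urst and J.\ Kevo, {\it Trace, Witten index, and generalized spectral flow for Robbin--Salamon-type operators with unbounded perturbations}, arXiv:2612.13868.

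\bibitem[GLMST11]{GLMST11} F.\ Gesztesy, Yu.\ Latushkin, K.\ A.\ Makarov, F.\ Sukochev, and Yu.\ Tomilov, {\it The index formula and the spectral shift function for relatively trace class perturbations}, Adv.\ Math.\ {\bf 227} (2011), 319--420.

\bibitem[GS88]{GS88} F.\ Gesztesy and B.\ Simon, {\it Topological invariance of the Witten index}, J.\ Funct.\ Anal.\ {\bf 79} (1988), 91--102.

\bibitem[GJWZ26]{GJWZ26} K.\ Guo, C.\ Jiang, P.\ Wang, and Z.\ Zhu, {\it Invariant subspace problem for trace-class perturbations of subnormal operators}, arXiv:2611.28933.

\bibitem[HH73]{HH73} J.\ W.\ Helton and R.\ E.\ Howe, {\it Integral operators: commutators, traces, index and homology}, Lecture Notes in Math.\ {\bf 345}, Springer, Berlin, 1973, 141--209.

\bibitem[Ke95]{Ke95} A.\ S.\ Kechris, {\it Classical Descriptive Set Theory}, Springer, New York, 1995.

\bibitem[OA26]{OA26} OpenAI, {\it Backward intertwiners and a transitive commutant}, preprint, 2026, github.com/openai/math.

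\bibitem[Pa26]{Pa26} {\it Invariant subspaces of paranormal operators}, preprint, arXiv:2612.33928.

\bibitem[Pi81]{Pi81} G.\ Pisier, {\it Remarques sur un r\'esultat non publi\'e de B.\ Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp.\ V, \'Ecole Polytechnique, Palaiseau, 1981.

\bibitem[Pu08]{Pu08} A.\ Pushnitski, {\it The spectral flow, the Fredholm index, and the spectral shift function}, Amer.\ Math.\ Soc.\ Transl.\ Ser.\ 2 {\bf 225} (2008), 141--155.

\bibitem[Ru82]{Ru82} D.\ Ruelle, {\it Characteristic exponents and invariant manifolds in Hilbert space}, Ann.\ of Math.\ {\bf 115} (1982), 243--290.

\bibitem[Si05]{Si05} B.\ Simon, {\it Trace Ideals and Their Applications}, 2nd ed., Amer.\ Math.\ Soc., Providence, RI, 2005.

\bibitem[Th86]{Th86} J.\ E.\ Thomson, {\it Invariant subspaces for algebras of subnormal operators}, Proc.\ Amer.\ Math.\ Soc.\ {\bf 96} (1986), 462--464.

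\end{thebibliography}

\end{document}
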